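\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HAC}{\mathbb{HA}}
\newcommand{\Loops}{\mathcal X}
\newcommand{\Lat}{\mathcal L}
\newcommand{\Pat}{\mathcal M}
\newcommand{\ee}{\mathbf e}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\HA}{HA}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
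\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}
\title[Analytic cyclic homology of group algebras]{Analytic cyclic homology of group algebras and crossed products in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the analytic cyclic homology of the group algebra of an arbitrary discrete group over a field of characteristic~$p$. It is the direct sum of the homology of the centralisers, taken over the conjugacy classes of elements of finite order prime to~$p$. More generally, we compute the analytic cyclic complex of the dagger completed crossed product for any group action on a unital dagger algebra. The main step is a $p$-adic bound for the Euler class on spaces of loops of large diameter, which holds in all finitely generated groups.
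\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a complete discrete valuation ring with uniformiser~$\pi$, fraction field~$K$ of characteristic~$0$ and residue field~$k$ of characteristic $p>0$. Building on~\cite{CCMT}, Meyer and Mukherjee~\cite{MM1} introduce dagger algebras as noncommutative counterparts of Monsky--Washnitzer algebras. Their examples are completed monoid algebras and crossed products. Their purpose is a cyclic homology theory for $k$-algebras with values in $K$-vector spaces. This theory, analytic cyclic homology, is constructed in \cite{CMM,MM2}. It has been computed for smooth curves, for Leavitt path algebras and for the noncommutative torus \cite{CMM,MM2,Muk}. Mukherjee~\cite{Muk} begins the study of group algebras. He shows that $V[G]\to V[G]^\dagger$ is isocohomological for hyperbolic groups, as a first step towards their cyclic homology.

Here we treat all groups. An element $g\in G$ is \emph{$p$-regular} if its order is finite and prime to~$p$. Let $Z_g$ be its centraliser. We prove that
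\begin{equation}\label{eq:intro}
\HA_i(k[G])\cong\HA_i(V[G]^\dagger)\cong
\bigoplus_{(g)\ p\text{-regular}}\ \bigoplus_{n\equiv i\bmod 2}H_n(Z_g;K)
\end{equation}
for every discrete group~$G$, where $(g)$ runs through conjugacy classes. This is a special case of Theorem~\ref{the:main}, which does the same for the crossed product by any action of~$G$ on a unital dagger algebra. The action need not be uniformly bounded. So analytic cyclic homology satisfies, for all groups and with coefficients, the kind of formula that the Baum--Connes and Farrell--Jones conjectures predict for K-theory.

There are two reasons to expect that a hypothesis on~$G$ would be needed. First, Burghelea's formula~\cite{Bur} for the periodic cyclic homology of $K[G]$ has further terms for elements of infinite order, and these do not always vanish. Secondly, computations for completed group algebras usually require quantitative control of conjugators and of fillings of cycles. Puschnigg~\cite{Pus} proves the archimedean analogue of~\eqref{eq:intro} for hyperbolic groups, where such control is available. The recent proofs of the Bass conjecture for $\mathbb C[G]$ and $\ell^1(G)$ in \cite{OA1,OA2} show, however, that traces of complex idempotents ignore elements of infinite order in every group. They suggested looking for a bound on the Euler class that only uses the length of loops. We do not use their results. A $p$-adic version of them, and the Bass conjecture over fields of characteristic~$p$, follow from our theorem (see Corollary~\ref{cor:traces}).

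The periodicity operator in the cyclic homology of a group algebra is the Euler class~$u$ of the circle action on a free loop space. Its nilpotence was first exploited by Eckmann~\cite{Eck} and Nistor~\cite{Nis}. We show that, in any finitely generated group and for any $\theta>0$, there is~$R$ such that a power of~$u$ is killed by $p^{\floor{\theta L}}$ on the space of loops of length at most~$L$ and diameter greater than~$R$, for all large~$L$. In a dagger completion, a loop of length~$L$ comes with a coefficient divisible by about $\pi^{\varepsilon L}$. This absorbs the denominator once $\theta$ is small compared to~$\varepsilon$. Hence only loops of bounded diameter contribute, and these are governed by the finite cyclic subgroups of~$G$.

Sections \ref{sec:loops} and~\ref{sec:diameter} prove the bound on the Euler class. They involve no algebra. The idea is to look for small pieces of a loop that fail to recur. Such pieces mark a sparse set of times on the circle, which bounds the Euler class. If this fails at all scales, then the loop is close to one of very few model loops, and Fourier analysis applies. To choose among competing pieces, we use the exponential shifts of Miller, Peng, Vladu and Xu~\cite{MPVX} together with Maurey's empirical method~\cite{Pis}.

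\section{Basic notions}
\label{sec:basic}

We use the terminology of~\cite{MM1} for bornological algebras. Let $\nu$ be the valuation with $\nu(\pi)=1$ and let $\hot$ be the completed tensor product. Chain complexes are $\Z/2$-graded. Quasi-isomorphisms refer to the underlying vector spaces.

\subsection{Crossed products}

Let $G$ act on a unital dagger algebra~$A$ by bounded automorphisms and let $D:=(A\rtimes G)^\dagger$. The letter~$S$ always denotes a finite symmetric subset of~$G$ containing~$1$, and $\ell$ is its word length. We put $\ell=\infty$ outside the subgroup generated by~$S$ and $\pi^\infty=0$.

Let $A^\ddagger$ be the completion of~$A$ in the subspace bornology from the linear growth bornology on $A\rtimes G$. The group~$G$ acts on it. If the action is uniformly bounded, then $A^\ddagger=A$ by \cite[Proposition~7.5]{MM1}.

\begin{lemma}\label{lem:crossed}
The algebra $A^\ddagger$ is a dagger algebra. The algebra~$D$ consists of the series $\sum a_g\delta_g$ with $a_g\in\pi^{\floor{\varepsilon\ell(g)}}U$ for some $S$, $\varepsilon>0$ and bounded $U\subseteq A^\ddagger$. A subset is bounded if and only if $S,\varepsilon,U$ may be chosen uniformly.
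\end{lemma}

\begin{proof}
The linear growth bornology is generated by the $G$-graded submodules
$\Sigma_\varepsilon=\sum_{n\ge1}\pi^{\floor{\varepsilon n}}(\sum_{s\in S}T\delta_s)^n$ with bounded $T\subseteq A$. Only $n\ge\ell(g)$ contributes in degree~$g$. So this component lies in $\pi^{\floor{\varepsilon\ell(g)/4}}U\delta_g$, where $U$ is the intersection of~$A$ with the bounded submodule $\Sigma_{\varepsilon/2}\cdot\sum_h V\pi^{\floor{\varepsilon\ell(h)/4}}\delta_h$. Conversely, the multiplication is bounded. Thus $(A\rtimes G)_{\mathrm{lg}}$ is the bornological tensor product of its subspace~$A$ with $V[G]_{\mathrm{lg}}$. Hence $D\cong A^\ddagger\hot V[G]^\dagger$, and the description of $V[G]^\dagger$ in \cite[Section~6]{MM1} gives the series. The subalgebra $A^\ddagger$ is a direct summand of~$D$ as a module, so it is a dagger algebra.
\end{proof}

\subsection{The analytic cyclic complex}

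Let $b$, $b'$, $t$ and $N$ be the operators of the cyclic bicomplex~\cite{Lod}, with the usual sign in~$t$.

\begin{definition}\label{def:Cr}
Let $r\ge0$. For a dagger algebra~$B$, let $C_r(B)$ be the space of sequences $(z_n,z'_n)_{n\in\N}$ with
\[
z_n,z_n'\in\pi^{\ceil{(r+\varepsilon)n}-c}\,T^{\hot(n+1)}\subseteq K\otimes B^{\hot(n+1)}
\]
for some $\varepsilon>0$, $c\in\N$ and complete bounded submodule $T\subseteq B$. Here $z_n$ has parity~$n$ and $z_n'$ has parity $n+1$. The boundary map is
\begin{equation}\label{eq:boundary}
\partial(z,z')=(bz+(1-t)z',\,Nz-b'z').
\end{equation}
\end{definition}

The analytic cyclic complex of~$B$ is a projective system $(\HAC(B)_m)_{m\ge1}$, and $\HA_*(B)$ is the homology of its homotopy limit~\cite{CMM}. To get $\HAC(B)_m$, one completes the tube algebra $\bigoplus\pi^{-\floor{n/m}}\Omega^{2n}B$ in its linear growth bornology, tensors with~$K$ and takes the $X$-complex. That bornology is cofinally generated by the submodules $\bigoplus\pi^{-\floor{\min\{n/m,\alpha n+c\}}}\Omega^{2n}T$ with bounded~$T$, $\alpha<1/m$ and $c\in\N$ (see \cite[Sections 3--4]{CMM}). So the identification of the $X$-complex with differential forms in~\cite{CQ} turns $\HAC(B)_m$ into the space of sequences
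\[
\omega_n\in\pi^{-\floor{\alpha n/2}-c}\,\Omega^nT
\]
for such $T,\alpha,c$. Its boundary~$\delta$ is $b-(1+\kappa)d$ on odd forms and $\mathsf B-\sum_{j<n}\kappa^{2j}b$ on~$\Omega^{2n}$. Here $\kappa=1-bd-db$, and $\mathsf B$ is Connes' operator.

We call $B$ \emph{fine mod~$\pi$} if $B/\pi B$ carries the fine bornology. The main theorem of~\cite{MM2} gives a natural isomorphism $\HA_*(B)\cong\HA_*(B/\pi B)$ in this case.

\begin{proposition}\label{pro:model}
Let $m\ge p$ and $r_m:=\frac12\bigl(\frac{\nu(p)}{p-1}-\frac1m\bigr)>0$. There are natural chain homotopy equivalences $\HAC(B)_m\to C_{r_m}(B)$, compatible with change of~$m$.
\end{proposition}

\begin{proof}
We check the denominators in the argument of Cuntz and Quillen~\cite{CQ}. The isomorphism $\Omega^nB\cong B^{\hot(n+1)}\oplus B^{\hot n}$ turns $b+\mathsf B$ into~$\partial$. On $\Omega^n$, we have $\kappa^{n+1}=1-db$ and $(\kappa^n-1)(\kappa^{n+1}-1)=0$. The first identity shows that all powers of~$\kappa$ map $\Omega^nT$ into $\Omega^n(T+T^2)$.

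Let $P$ be the projection onto the generalised $1$-eigenspace of~$\kappa^2$. Put $y=\kappa^2$, $M=n(n+1)$ and $q=1+y+\dots+y^{M-1}$. Then $(1-y)^2q^2=0$ and $M-q\in(1-y)\Z[y]$. Expanding $M^3=(q+(M-q))^3$ shows that $P$ and $(1-P)(1-y)^{-1}$ lie in $M^{-3}\Z[y]$. Denominators of valuation $O(\log n)$ do not affect our growth conditions. So both operators act on both complexes.

On the range of $1-P$, we have $\mathsf B=0$, and $d(1-\kappa)^{-1}$ contracts~$b$. There $\delta$ vanishes on even forms and is invertible on odd forms, because $(b-(1+\kappa)d)^2=\kappa^2-1$. On the range of~$P$, the map~$\delta$ is $\mathsf B-nb$ on $\Omega^{2n}$ and $b-\mathsf B/(n+1)$ on $\Omega^{2n+1}$. Multiplication by $(-1)^nn!$ on $\Omega^{2n}\oplus\Omega^{2n+1}$ turns this into $b+\mathsf B$. It matches the growth conditions because $\nu(n!)=\nu(p)n/(p-1)+O(\log n)$.
\end{proof}

\subsection{The cyclic nerve}
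\label{sec:nerve}

An arrow $[n]\to[n']$ in the cyclic category is a nondecreasing map $\varphi\colon\Z\to\Z$ with $\varphi(i+n+1)=\varphi(i)+n'+1$, up to adding multiples of $n'+1$. Let $X_n$ be the set of sequences $x\colon\Z\to G$ with $x_{i+n+1}=gx_i$ for some $g\in G$, modulo left translation. These sets form a cyclic set~$X$ by $x\mapsto x\varphi$. The increments $g_i=x_{i-1}^{-1}x_i$ identify $X_n$ with $G^{n+1}$, and $g_0\dotsm g_n$ is conjugate to~$g$. Put
\[
\ell(x):=\ell(g_0)+\dots+\ell(g_n),\qquad
X^R:=\{x:\ell(x_i^{-1}x_j)\le R\text{ for all }i,j\in\Z\}.
\]
Then $\ell(x\varphi)\le\ell(x)$, and $X^R$ is a cyclic subset.

We decompose chains of~$D$ along~$X$. Let $T=\bigoplus T_g\subseteq D$ be a $G$-graded bounded submodule with $1\in T$ and let $\eta>0$. Let $T'_g$ be the image in~$D$ of the $\pi$-adic completion of the $g$-component of the bounded submodule $\sum_{j\ge1}\pi^{\floor{\eta j}}T^j$. For $x\in X_n$, let $\Lat(x)$ be the closure in $T'_{g_0}\hot\dotsm\hot T'_{g_n}$ of the $(g_0,\dots,g_n)$-component of
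\[
\sum_{j_0,\dots,j_n\ge0}\pi^{\floor{\eta(j_0+\dots+j_n)}}\,T^{j_0}\otimes\dots\otimes T^{j_n},\qquad T^0:=V\cdot1.
\]
It is torsion-free and $\pi$-adically complete. Faces, degeneracies and cyclic permutations give functorial maps $\Lat(x)\to\Lat(x\varphi)$. We call $\Lat$ a \emph{lattice}. It contains $\pi^{\floor{\eta(n+1)}}T_{g_0}\otimes\dots\otimes T_{g_n}$, and $\eta$ may be arbitrarily small. So Lemma~\ref{lem:crossed} identifies $C_r(D)$ with the space of families $(z_x,z'_x)_{x\in X}$ with
\begin{equation}\label{eq:growth}
z_x,z_x'\in\pi^{\ceil{(r+\varepsilon)n}+\ceil{\varepsilon\ell(x)}-c}\Lat(x)\qquad\text{for }x\in X_n,
\end{equation}
for some $S$, $\varepsilon>0$, $c$ and~$\Lat$. Let $C_r^{\mathrm{fin}}(D)$ be the subcomplex of families that are supported in~$X^R$ for some $S$ and~$R$.

\section{The cost of a set of loops}
\label{sec:loops}

In this section and the next, $G$ is generated by~$S$ and $d(x,y):=\ell(x^{-1}y)$. A \emph{path} is a right continuous step function $\gamma\colon\R\to G$. Its \emph{diameter} is that of $\gamma(\R)$. Its \emph{variation} $\Var(\gamma;I)$ on an interval~$I$ is the sum of $d(\gamma(t-),\gamma(t))$ over $t\in I$.

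Let $L\ge1$ be an integer. A \emph{loop} is a path with $\gamma(t+L)=g\gamma(t)$ for some $g\in G$ and $\Var(\gamma;[0,L))\le L$. Let $\Loops_L$ be the set of loops modulo left translation. The distance between $\gamma$ and~$\gamma'$ is the infimum over $h\in G$ of the measure of $\{t\in[0,2L]:h\gamma(t)\ne\gamma'(t)\}$. If this measure is less than~$L$, then $h\gamma$ and~$\gamma'$ have the same~$g$, and $d(h\gamma(t),\gamma'(t))\le2L$ for all~$t$. This makes all the integrals below continuous in~$\gamma$. The circle $\T=\R/L\Z$ acts continuously on~$\Loops_L$ by translating time. Let $\ee$ be the standard character of~$\R/\Z$.

\begin{definition}
A $\T$-invariant subset $Y\subseteq\Loops_L$ \emph{admits the weights} $q_1,\dots,q_n\in\Z\setminus\{0\}$ if there are continuous functions $f_1,\dots,f_n\colon Y\to\mathbb C$ without common zero such that $f_i(s\cdot\gamma)=\ee(q_is/L)f_i(\gamma)$. Its \emph{cost} is the least exponent of~$p$ in such a product $q_1\dotsm q_n$. It is~$\infty$ if no weights exist.
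\end{definition}

\begin{theorem}\label{the:loops}
For any $\theta>0$ there is~$R$ such that, for all sufficiently large~$L$, the loops in $\Loops_L$ of diameter greater than~$R$ form a set of cost at most $\theta L$.
\end{theorem}

The proof occupies Section~\ref{sec:diameter}. It uses three general lemmas.

\begin{lemma}\label{lem:subadditive}
$\cost(Y\cup Y')\le\cost(Y)+\cost(Y')$ for all invariant subsets $Y,Y'$.
\end{lemma}

\begin{proof}
Let $f\colon Y\to\mathbb C^n$ be equivariant with $\abs f=1$. A partition of unity gives an open set $O\supseteq Y$ and a bounded continuous map $f'\colon O\to\mathbb C^n$ with $\abs{f'-f}<1/2$ on~$Y$. Shrink $O$ to make it invariant and average~$f'$ to make it equivariant. Multiply by a continuous invariant function that is positive exactly on~$O$, and extend by zero. This gives an equivariant map on~$\Loops_L$ without zeros in~$Y$. Do the same for~$Y'$ and take the direct sum.
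\end{proof}

\begin{lemma}\label{lem:gap}
Let $M\subseteq Y\times\T$ be closed and invariant. Assume that each fibre $M_\gamma$ is nonempty and misses a closed interval of length~$w$. Then $Y$ admits the weights $1,\dots,\floor{L/w}$. Hence $\cost(Y)\le L/w$.
\end{lemma}

\begin{proof}
Rescale the circle to length~$1$ and put $n=\ceil{L/w}$. After a rotation, $M_\gamma$ misses $(-\alpha,\alpha)$ with $\frac1{2n}<\alpha\le\frac12$. Let $Q(t)=\sum_{j=1}^{n-1}\operatorname{Im}\ee(j/2n)\,\ee(jt)$. Then $\int\operatorname{Re}\ee(t)\abs{Q(t)}^2\,dt=\operatorname{Re}\ee(1/2n)\int\abs Q^2$. So $(\operatorname{Re}\ee(\alpha)-\operatorname{Re}\ee(t))\abs{Q(t)}^2$ has negative mean and is nonnegative on~$M_\gamma$. Subtracting the mean gives a real trigonometric polynomial of degree less than~$n$ and mean zero that is positive on~$M_\gamma$.

Positivity on $M_\gamma$ is a convex condition on the polynomial and an open condition on~$\gamma$. A partition of unity and averaging therefore give a continuous equivariant choice of such polynomials. Their Fourier coefficients in degrees $1,\dots,n-1$ have no common zero. The exponent of~$p$ in $(n-1)!$ is at most $n-1$.
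\end{proof}

For a real random variable~$Z$, let $\norm Z_\psi:=\inf\{\eta>0:\E\,e^{\abs Z/\eta}\le2\}$. By Jensen's inequality, the maximum of the absolute values of $n$ variables of norm at most~$\eta$ has norm at most $\eta\log_2(2n)$.

\begin{lemma}\label{lem:selection}
Let $H$ exceed a suitable absolute constant. Let $I$ be a finite set and let $\Sigma,\Gamma\subseteq\R^I$ with $\abs\Gamma\le e^H$. Assume that for each $x\in\Sigma$ there is a random vector $x'\in\R^I$ that lies in~$\Gamma$ with probability at least~$3/4$ and satisfies $\norm{x'_i-x_i}_\psi\le H^{-1/10}$ for all~$i$. Then there are $\zeta_i\in[0,\log(4\abs I)]$ such that, for every $x\in\Sigma$, fewer than $J:=200H/\log H$ indices maximise $x_i+\zeta_i$.
\end{lemma}

\begin{proof}
Put $\eta=H^{-1/10}$. Choose the $\zeta_i$ independently with density $e^{-t}$ on $[0,\infty)$. They are all at most $\log(4\abs I)$ with probability at least~$3/4$. For fixed $y\in\R^I$, the probability that more than $l$ of the numbers $y_i+\zeta_i$ lie within~$t$ of their maximum is at most $(1-e^{-t})^l$ (compare~\cite{MPVX}). Indeed, condition on the $(l+1)$st largest value and on the $l$ indices that exceed it. Each of them exceeds it by more than~$t$ with probability at least $e^{-t}$, independently.

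Thus the probability that $n/2$ of these numbers lie within $4\eta\log n$ of the maximum is at most $(1-n^{-4\eta})^{n/3}$. For $J\le n\le H^2$, this is at most $H^{-n/60}\le e^{-3H}$. For $n>H^2$, it is at most $\exp(-n^{3/4})$. Summing over $n\ge J$ and $y\in\Gamma$, we find $\zeta_i$ in the required range such that
\begin{itemize}
\item[$(*)$] for all $y\in\Gamma$ and $n\ge J$, fewer than $n/2$ of the numbers $y_i+\zeta_i$ lie within $4\eta\log n$ of their maximum.
\end{itemize}

Suppose that $x\in\Sigma$ has at least $J$ maximisers. Subtract $\max_i(x_i+\zeta_i)$ from $x_i+\zeta_i$ and $x'_i+\zeta_i$ and call the results $z_i$ and~$z_i'$. Let $n_l$ be the number of~$i$ with $z_i\ge-l\eta$. Choose $l\in\N$ maximising $2^{-l}n_l$ and put $n=n_l$. Then $n\ge2^lJ$, and
\[
\E\sum_ie^{z_i'/\eta}\le2\sum_ie^{z_i/\eta}\le2\sum_{j\ge0}2^jn\,e^{1-j}\le21n.
\]
So $\max z_i'\le\eta\log(84n)$ with probability at least~$3/4$. Each event $\abs{z_i'-z_i}>3\eta$ has probability less than $1/10$. So with probability at least $4/5$, at least $n/2$ indices satisfy $z'_i\ge-(l+3)\eta$. Both events occur together with $x'\in\Gamma$ with positive probability. This contradicts~$(*)$ because $\log(84n)+\log_2n+3\le4\log n$.
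\end{proof}

\section{Loops of large diameter}
\label{sec:diameter}

We prove Theorem~\ref{the:loops} by removing sets of small cost from~$\Loops_L$ until only loops of bounded diameter remain. Let $a=1/1000$, let $\Delta_0$ be a large integer and put
\[
\Delta_{j+1}:=\Delta_j^{1+a},\qquad\omega_j:=\sqrt{\log\Delta_j},\qquad\vartheta:=\sum_{j\ge0}\omega_j^{-1}.
\]
Then $\vartheta\to0$ for $\Delta_0\to\infty$. Constants called $C$ depend only on~$\abs S$, and $\Delta_0$ is large compared to them. Constants called~$C'$ may also depend on~$\Delta_0$, but not on~$L$.

A path is \emph{tame} if $\Var(\gamma;I)\le8\abs I$ for all intervals~$I$ of length $\abs I\ge\Delta_0$.

\begin{lemma}\label{lem:tame}
The loops that are not tame form a set of cost at most $L/\Delta_0$.
\end{lemma}

\begin{proof}
Let $M_\gamma$ be the set of~$s$ with $\Var(\gamma;(s-2\Delta_0,s+2\Delta_0))\le4\Delta_0$. It is nonempty by averaging. It has closed graph because the variation on an open interval is lower semicontinuous. If it meets all closed intervals of length~$\Delta_0$, then $\gamma$ is tame. Now use Lemma~\ref{lem:gap}.
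\end{proof}

\subsection{Approximation by patterns}

A \emph{pattern} of length~$\Delta$ is a step function $v\colon[0,\Delta)\to G$. For a path~$\gamma$, $h\in G$ and $s\in\R$, put $\lambda=\Delta^a$ and
\[
F_v(h,s):=\frac1\Delta\int_0^\Delta d\bigl(hv(t),\gamma(s+t)\bigr)\,dt,\qquad
f_v(s):=-\frac1\lambda\log\sum_{h\in G}e^{-\lambda F_v(h,s)}.
\]
We omit $\gamma$ from the notation. Let $F_v(s):=\min_hF_v(h,s)$. If $\gamma$ is tame and $\Delta\ge\Delta_0$, then these functions are $8$-Lipschitz in~$s$. For loops, $F_v(s)$ and $f_v(s)$ are $L$-periodic.

If $F_v(h,s)\le\rho$, then the integrand is at most $2\rho$ for half of the time. So at most $2\abs S^{2\rho}$ elements~$h$ have this property. Hence $\sum_he^{-CF_v(h,s)}\le C$, which implies
\begin{equation}\label{eq:softmin}
f_v(s)\le F_v(s)\le f_v(s)+C(F_v(s)+1)/\lambda.
\end{equation}

When working at a fixed scale~$j$, we abbreviate
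\[
\Delta=\Delta_j,\qquad\omega=\omega_j,\qquad w=\Delta/\omega,\qquad\delta=\Delta_0\Delta^{-3a}.
\]
We define finite sets $\Pat_j$ of patterns of length~$\Delta_j$. The set $\Pat_0$ consists of the constant pattern~$1$. A pattern in $\Pat_{j+1}$ is made of translates of a single $v\in\Pat_j$: it equals $h_iv(t-s_i)$ on $[s_i,s_{i+1})\cap[0,\Delta_{j+1})$, where $s_0=0$, $h_0=1$,
\begin{equation}\label{eq:glue}
s_{i+1}-s_i\in[\Delta-5w,\Delta-w]\cap\Delta^{-1}\Z,
\end{equation}
and some value of $h_iv$ lies within distance $20\omega\Delta_0$ of some value of $h_{i+1}v$. There are at most $2\Delta^a$ pieces. By induction, patterns in $\Pat_j$ have at most $\Delta_j^2$ steps. So each new piece may be chosen in at most $\Delta^6\abs S^{20\omega\Delta_0}$ ways. Another induction gives
\begin{equation}\label{eq:count}
\log\abs{\Pat_j}\le\Delta_0\Delta_j^{2a}.
\end{equation}

A \emph{test} at scale~$j$ is a pair $i=(v,\tau)$ with $v\in\Pat_j$ and $\tau\in\delta\Z\cap[0,10\Delta_0]$. Its \emph{score} is
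\begin{equation}\label{eq:score}
\sigma_i(s):=\min\Bigl\{\tau-f_v(s),\ \inf_{s+w\le s'\le s+3w}f_v(s')-\tau\Bigr\}.
\end{equation}
A positive score means that $v$ occurs at time~$s$ and fails to recur shortly afterwards. A tame loop is \emph{$j$-irregular} if $\sigma_i(s)\ge\delta$ for some test at scale~$j$ and some~$s$. This is impossible for $w\ge L$. A tame loop is \emph{regular} if it is $j$-irregular for no~$j$.

\begin{lemma}\label{lem:approx}
Let $\gamma$ be regular. For all $j$ and~$s$, there is $v\in\Pat_j$ with $F_v(s)\le9\Delta_0$.
\end{lemma}

\begin{proof}
We prove the bound $R_j=\Delta_0(8+C\sum_{i<j}\omega_i^{-1})\le9\Delta_0$ by induction. It holds for $j=0$ by tameness. Assume it for~$j$. We may take $s=0$. Choose $v\in\Pat_j$ with $F_v(0)\le R_j$.

If $f_v(s')\le\rho$ with $0\le\rho\le10\Delta_0-2\delta$, then a test with $\rho+\delta\le\tau<\rho+2\delta$ gives $s''\in[s'+w,s'+3w]$ with $f_v(s'')\le\rho+3\delta$. Start at~$0$ and repeat this $\ceil{2\omega\Delta^a}$ times. The total increase is at most $\Delta_0\Delta^{-a}$. By~\eqref{eq:softmin} and the Lipschitz bound, every interval of length $4w$ in $[0,2\Delta_{j+1}]$ contains a point of $\Delta^{-1}\Z$ where $F_v\le R':=R_j+C\Delta_0\Delta^{-a}$. So there are $s_i$ as in~\eqref{eq:glue} and $h_i$ with $F_v(h_i,s_i)\le R'$.

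Consecutive intervals $[s_i,s_i+\Delta)$ overlap in length at least~$w$. At some time in the overlap, the distances of the two translates of~$v$ from~$\gamma$ add up to at most $2\omega R'\le20\omega\Delta_0$. So the pieces form a translate of a pattern in $\Pat_{j+1}$. There are at most $\Delta_{j+1}/(\Delta-5w)+1$ of them. Hence the average distance from~$\gamma$ is at most
\[
R'\bigl((1-5/\omega)^{-1}+\Delta^{-a}\bigr)\le R_j+C\Delta_0/\omega.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:irregular}
The $j$-irregular loops form a set of cost at most $CL/\omega_j$.
\end{lemma}

\begin{proof}
Let $I$ be the set of tests and $\beta=\Delta^{6a}$. Then $\beta\delta>\log(4\abs I)$ by~\eqref{eq:count}. A tame path gives a vector with entries $x_i=\beta\sup_{0\le s\le\Delta}\sigma_i(s)$. We claim that Lemma~\ref{lem:selection} applies to the set of these vectors, with $H=C\Delta$.

The vector only depends on $\gamma|_{[0,3\Delta]}$, and we may assume $\gamma(0)=1$. Split the jumps into $n\le24\Delta$ unit steps. On this interval, the point mass at $\gamma(t)$ is
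\[
[y_0]+\sum_{i=1}^n1_{[t_i,\infty)}(t)\bigl([y_i]-[y_{i-1}]\bigr),\qquad y_0=1,\quad d(y_{i-1},y_i)=1,
\]
with $t_1\le\dots\le t_n$. We round the times without bias, as in~\cite{RG}. Let $t^{(l)}:=2^{-l}\floor{2^lt}$. Choose $l_i\ge1$ independently, equal to~$l$ with probability $2^{-l}$, and replace $1_{[t_i,\infty)}$ by
\[
1_{[t_i^{(0)},\infty)}-2^{l_i}\,1_{[t_i^{(l_i-1)},\,t_i^{(l_i)})}.
\]
The error has mean zero and $L^1$-norm at most~$2$. Since $F_v(h,s)$ is linear in the point masses, this defines random variables $F'_v(h,s)$ and then $f'_v(s)$. The difference $F'-F$ is a sum of $n$ independent centred terms bounded by $2/\Delta$. Hoeffding's lemma gives $\E\,e^{\pm\sqrt\Delta(F'-F)}\le C$.

Now $e^{-\lambda(f'-f)}$ is a convex combination of the terms $e^{-\lambda(F'-F)}$, $h\in G$, with deterministic coefficients. The functions $y\mapsto y^{\pm\sqrt\Delta/\lambda}$ are convex. Hence $\E\,e^{\pm\sqrt\Delta(f'-f)}\le C$ and $\norm{f_v'(s)-f_v(s)}_\psi\le C/\sqrt\Delta$. Define $x'$ like~$x$, with $f'_v(\floor{\Delta s}/\Delta)$ in place of $f_v(s)$. This involves $O(\Delta^2)$ times, and \eqref{eq:score} is $1$-Lipschitz in~$f_v$ for the supremum norm. So
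\[
\norm{x_i'-x_i}_\psi\le C\beta\Delta^{-1/2}\log\Delta\le H^{-1/10}.
\]
We have $\sum l_i\le8n$ with probability at least~$3/4$. The vector $x'$ is determined by the word $(y_i)$, the nondecreasing integers $t_i^{(0)}$, the numbers~$l_i$ and $\sum l_i$ binary digits. On this event, there are at most $e^{C\Delta}$ possibilities in all. This proves the claim. We get shifts~$\zeta_i$ and $J\le C\Delta/\log\Delta$.

If $\sigma_i(s)>0$ and $\sigma_i(s')>0$, then $\abs{s-s'}\notin[w,3w]$. So $\{\sigma_i>0\}$ splits into clusters of diameter at most~$w$ that are at least $3w$ apart. The cluster of~$s$ is $\{\sigma_i>0\}\cap[s-2w,s+2w]$. Its barycentre for the measure $\sigma_i(t)\,dt$ depends continuously on $(\gamma,s)$ where $\sigma_i(s)>0$.

For a $j$-irregular loop~$\gamma$, consider the pairs $(i,s)\in I\times\R$ that maximise $\beta\sigma_i(s)+\zeta_i$. They satisfy $\sigma_i(s)>0$ because $\beta\delta>\max\zeta_i$. Let $M_\gamma$ be the set of barycentres of their clusters. It is nonempty, periodic and equivariant, and it has closed graph. For $s$ in an interval of length~$\Delta$, at most $J$ tests occur, by the claim applied to a translate of~$\gamma$. Each has at most $\omega$ clusters there. So $M_\gamma$ has at most $2J\omega$ points in any interval of length~$\Delta$, and it misses a closed interval of length $\Delta/(4J\omega)$. Lemma~\ref{lem:gap} bounds the cost by $4J\omega L/\Delta\le CL/\omega$.
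\end{proof}

\subsection{Regular loops}

Now fix $\Delta_0$ and let $L$ be large. Choose $j$ with $L\le\Delta:=\Delta_j\le L^{1+a}$. Let $\mathcal N$ be the set of patterns $t\mapsto v(t)y$ with $v\in\Pat_j$ and $\ell(y)\le18\Delta_0$. For $v\in\mathcal N$ and a regular loop~$\gamma$, let
\[
c_v(h,s):=\Delta^{-1}\cdot\bigl|\{t\in[0,\Delta):\gamma(s+t)=hv(t)\}\bigr|.
\]
This is a probability vector in~$h$, and it is $16$-Lipschitz in~$s$ for the $\ell^1$-norm. Put $\kappa_0:=\frac12\abs S^{-18\Delta_0}$. By Lemma~\ref{lem:approx} and Markov's inequality, any regular loop satisfies
\begin{equation}\label{eq:correlation}
c_v(h,0)\ge\kappa_0\qquad\text{for some }v\in\mathcal N,\ h\in G.
\end{equation}

Divide $[\kappa_0/2,\kappa_0]$ into $2/\kappa_0+1$ equal intervals. For each of them, choose a continuous function~$\phi$ that vanishes outside its interior and is~$1$ at its midpoint. Choose a polynomial~$Q$ with $\abs{Q(y)-\phi(y)}\le y/10$ on $[0,1]$. We call the functions
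\[
W(s):=\sum_{h\in G}Q(c_v(h,s))
\]
for these $Q$ and $v\in\mathcal N$ \emph{signals}. They are $L$-periodic and $C'$-Lipschitz in~$s$ and continuous in $\gamma\in\Loops_L$. There are at most $\exp(C'L^{3a})$ signals by~\eqref{eq:count}.

The Fourier coefficients of a signal satisfy
\begin{equation}\label{eq:wiener}
\sum_{q\in\Z}\abs{\widehat W(q)}\le C'.
\end{equation}
Indeed, $\sum_hc_v(h,s)^n$ is the probability that $(\gamma(s+t_i))_i$ and $(v(t_i))_i$ have the same orbit in $G\backslash G^n$, for uniform $t_1,\dots,t_n\in[0,\Delta)$. The differences $t_i-t_1$ range over a set of volume at most $(2\Delta)^{n-1}$. Fix them and average over~$t_1$. After periodisation, the result is a sum over orbits~$o$ of convolutions $\phi_o*\phi'_o$ on~$\T$, where $\phi_o,\phi'_o\ge0$, $\sum\phi_o=1$ and $\sum\phi'_o\le2$. The $\ell^1$-norm of its Fourier series is at most $\sum\norm{\phi_o}_2\norm{\phi'_o}_2\le2$. This gives~\eqref{eq:wiener}.

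\begin{lemma}\label{lem:global}
Let $L^{-1/9}\le\delta\le1$. Take at most $2L^2$ translation invariant real functionals~$\Psi$ on bounded $L$-periodic functions, each $1$-Lipschitz for the supremum norm. Assume that the sets of regular loops with $\Psi(W)>0$, for all $\Psi$ and all signals~$W$, admit one and the same list of weights, of cost~$c$. Then the regular loops with $\Psi(W)\ge\delta$ for some $\Psi,W$ form a set of cost at most $2L^{1/50}\delta^{-4}c$.
\end{lemma}

\begin{proof}
Let $I$ be the set of pairs $(\Psi,W)$, $\beta=L^{5a}/\delta$, $M=\ceil{\beta^3}\le L$ and $H=2\beta^4$. Then $\beta\delta>\log(4\abs I)$. We apply Lemma~\ref{lem:selection} to the vectors $(\beta\Psi(W))\in\R^I$ of regular loops.

Choose $t_1,\dots,t_M\in[0,2\Delta]$ independently and uniformly. Round $t_i$ down to $t_i^*\in\Delta^{-2}\Z$. For $s\in[0,L]$, put
\[
c'_v(h,s):=\tfrac2M\,\#\{i:t_i^*-s\in[0,\Delta),\ \gamma(t_i)=hv(t_i^*-s)\}.
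\]
Since $v$ has at most $\Delta^2$ steps, $\E c'_v(\cdot,s)$ is within $C/\Delta$ of $c_v(\cdot,s)$ in $\ell^1(G)$. The vector $c'_v(\cdot,s)$ is an average of $M$ independent vectors of $\ell^2$-norm at most~$2$. So its $\ell^2$-distance from its mean has expectation at most $2/\sqrt M$. By the bounded differences inequality, this distance has $\psi$-norm at most $C/\sqrt M$.

The linear term of~$Q$ contributes a constant to~$W$. The other terms are $C'$-Lipschitz for the $\ell^2$-norm on vectors of $\ell^1$-norm at most~$2$. Replace $c_v(\cdot,s)$ by $c'_v(\cdot,\floor{Ls}/L)$ in those terms, for $s\in[0,L)$, and call the resulting periodic function~$W'$. Then
\[
\norm{\beta\Psi(W')-\beta\Psi(W)}_\psi\le C'\beta M^{-1/2}\log L\le H^{-1/10}.
\]
We count the outcomes. By Lemma~\ref{lem:approx}, after translating~$\gamma$ there is $\tilde v\in\Pat_{j+1}$ with $\E\,d(\tilde v(t_i),\gamma(t_i))\le9\Delta_0\Delta^a$. With probability at least~$3/4$, these $M$ distances add up to at most $C'ML^{2a}$. All functions~$W'$ are determined by $\tilde v$, the times $t_i^*$, the values $\tilde v(t_i)$ and the elements $\tilde v(t_i)^{-1}\gamma(t_i)$. This leaves at most $\exp(ML^{4a})\le e^H$ possibilities.

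So there are shifts for which each regular loop has at most $H$ maximisers in~$I$. On the set in question, all maximisers satisfy $\Psi(W)>0$. Partition this set by the number of maximisers. On each part, the set of maximisers is locally constant. So each part is a disjoint union of relatively open invariant sets that admit the given weights. Hence it admits them too. Lemma~\ref{lem:subadditive} bounds the cost by~$Hc$.
\end{proof}

A regular loop \emph{oscillates} if some signal has $\min W\le0.1$ and $\max W\ge0.9$.

\begin{lemma}\label{lem:oscillate}
The oscillating loops form a set of cost $o(L)$.
\end{lemma}

\begin{proof}
Let $w=L^{1/10}$ and
\[
\Psi(W):=\min\Bigl\{\sup W-0.8,\ 0.8-\inf_t\sup_{[t,t+w]}W\Bigr\}.
\]
Where $\Psi(W)>0$, Lemma~\ref{lem:gap} applies to $\{s:W(s)\ge0.8\}$. The same holds for $1-W$. By Lemma~\ref{lem:global}, the loops with $\Psi(W)\ge0.1$ or $\Psi(1-W)\ge0.1$ for some signal have cost $O(L^{1/50+9/10})$.

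Any other oscillating loop has a signal that takes values above $0.7$ and below $0.3$ in every closed interval of length~$w$. It is Lipschitz, so its variance is at least $1/(C'w)$. By~\eqref{eq:wiener}, there is $q\neq0$ with $\abs{\widehat W(q)}\ge L^{-1/9}$. We may take $q>0$, and the Lipschitz bound forces $q\le L^2$. Where $\widehat W(q)\neq0$, a power of it has the weight $\operatorname{lcm}(1,\dots,L^2)$, of cost at most $2\log_pL$. Lemma~\ref{lem:global} for the functionals $\abs{\widehat W(q)}$ bounds the cost of these loops by $O(L^{1/50+4/9}\log L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:loops}}]
Let $\gamma$ be regular and not oscillating. Take $v,h$ as in~\eqref{eq:correlation}. At most $2/\kappa_0$ of the numbers $c_v(h',0)$ are $\ge\kappa_0/2$. So one of our intervals has none of them in its interior. The corresponding signal has $W(0)\le0.1$. If $c_v(h,s)$ were equal to the midpoint of this interval, then $W(s)\ge0.9$. So by continuity, $c_v(h,s)\ge\kappa_0/2$ for all $s\in\R$.

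Let $\mu(y)$ be the density of $\gamma^{-1}(y)$ in~$\R$. It vanishes if $g$ has infinite order, and $\gamma$ is periodic otherwise. Averaging $c_v(h,s)$ over~$s$ gives $y$ with $\mu(y)\ge\kappa_0/2$. The function
\[
\Theta(s):=\int_s^{s+1}\max\{0,\mu(\gamma(t))-\kappa_0/4\}\,dt
\]
is $L$-periodic, continuous in $(\gamma,s)$, and has mean at least $\kappa_0^2/8$. By Lemma~\ref{lem:gap}, those of our loops for which $\{\Theta\ge\kappa_0^2/8\}$ misses a closed interval of length~$\Delta_0$ have cost at most $L/\Delta_0$.

The others visit the set $\{\mu>\kappa_0/4\}$ in every time interval of length $\Delta_0+1$. This set has at most $4/\kappa_0$ elements. Consecutive visits are at distance at most $32\Delta_0$ by tameness. So these loops have diameter at most $R:=32\Delta_0(4/\kappa_0+2)$, which does not depend on~$L$.

By Lemmas \ref{lem:subadditive}, \ref{lem:tame}, \ref{lem:irregular} and~\ref{lem:oscillate}, the loops of diameter greater than~$R$ have cost at most $(2/\Delta_0+C\vartheta)L+o(L)$. Choose $\Delta_0$ with $2/\Delta_0+C\vartheta<\theta$.
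\end{proof}

\section{Localisation at finite subsets}
\label{sec:localisation}

We return to $D=(A\rtimes G)^\dagger$ for an arbitrary group~$G$.

\begin{theorem}\label{the:localisation}
The inclusion $C_r^{\mathrm{fin}}(D)\to C_r(D)$ is a quasi-isomorphism for all $r\ge0$.
\end{theorem}

We first translate Theorem~\ref{the:loops} into algebra. For a cyclic $V$-module~$E$, let $\CC_r(E)$ be $\bigoplus_n(E_n\oplus E_n)$ with the boundary~\eqref{eq:boundary}, where $b$ and~$b'$ on~$E_n$ are multiplied by $\pi^{\ceil{rn}-\ceil{r(n-1)}}$. This functor is exact. If $E$ is torsion-free, we identify $\CC_r(E)$ with $\bigoplus\pi^{\ceil{rn}}(E_n\oplus E_n)$ with the boundary~\eqref{eq:boundary} itself. Let $\widehat{\CC}_r(E)$ be its $\pi$-adic completion.

\begin{lemma}\label{lem:rows}
\textup{(1)} If each $E_n$ is a direct summand of a $\Z/(n+1)$-module induced from the trivial subgroup, then $\CC_r(E)$ is acyclic.

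\textup{(2)} If $E$ is torsion-free and $\pi^c$ kills the homology of $\CC_r(E)$, then it kills the homology of $\widehat{\CC}_r(E)$.
\end{lemma}

\begin{proof}
The filtration by~$n$ is increasing and exhaustive. Its subquotients compute Tate cohomology of $\Z/(n+1)$. This gives~(1), as in Kaledin's co-periodic theory~\cite{Kal}.

Write a cycle in the completion as $z=z_0+\pi^{c+1}z_1$ with $z_0\in\CC_r(E)$. Then $\pi^{-c-1}\partial z_0$ is a cycle in $\CC_r(E)$. So $\partial z_0=\pi\partial y$ with $y\in\CC_r(E)$. Thus $z$ is the sum of the cycle $z_0-\pi y$ and $\pi$ times a cycle in the completion. Iterating gives $z=\sum\pi^ic_i$ with cycles $c_i\in\CC_r(E)$, and (2) follows.
\end{proof}

Fix $S$, $R$ and~$L$. Let $\mathcal C$ be the category whose objects are the $x\in X\setminus X^R$ with $\ell(x)\le L$, with an arrow $x\varphi\to x$ for each $\varphi$ such that $x\varphi$ is an object. For a lattice~$\Lat$ and a contravariant functor~$Q$ from~$\mathcal C$ to Abelian groups, put
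\[
E(Q)_n:=\bigoplus_{x\in\mathcal C\cap X_n}Q(x)\otimes_\Z\Lat(x).
\]
This is a cyclic module if $\varphi$ acts by zero on the summand~$x$ whenever $x\varphi\in X^R$. The functor $Q\mapsto E(Q)$ is exact because $\Lat$ is torsion-free. Write $E^L:=E(\Z)$.

\begin{proposition}\label{pro:torsion}
Let $\theta>0$ and choose $R$ by Theorem~\textup{\ref{the:loops}} for the group generated by~$S$. For all large~$L$, $p^{\floor{\theta L}}$ kills the homology of $\widehat{\CC}_r(E^L)$, for any lattice and any $r\ge0$.
\end{proposition}

\begin{proof}
Let $Y\subseteq\Loops_L$ be the set of loops of diameter greater than~$R$. Let $\Xi_n$ be the space of right continuous nondecreasing maps $\xi\colon\R\to\Z$ with $\xi(t+L)=\xi(t)+n+1$, up to adding multiples of $n+1$. This is the standard cocyclic space. The circle acts freely on it, and the quotient is the $n$-simplex of the lengths of the level sets. For $x\in\mathcal C\cap X_n$, let $O_x:=\{\xi\in\Xi_n:x\xi\in Y\}$. The quotient $O_x/\T$ is the simplex with some proper closed faces removed, so it is contractible. The spaces $O_x$ form a functor on~$\mathcal C$ with compatible equivariant maps to~$Y$. We get maps
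\[
B\mathcal C\xleftarrow{\ \simeq\ }\operatorname*{hocolim}_{x\in\mathcal C}\,(E\T\times_\T O_x)\to E\T\times_\T Y\to B\T.
\]
Let $u\in H^2(B\mathcal C;\Z)$ come from the generator of $H^2(B\T;\Z)$. If $Y$ admits the weights $q_1,\dots,q_n$, then the corresponding sum of line bundles on $E\T\times_\T Y$ has a section without zeros. So its Euler class vanishes, and $q_1\dotsm q_n\,u^n=0$.

The ring $H^*(B\mathcal C;\Z)$ is the Yoneda algebra $\operatorname{Ext}^*(\Z,\Z)$ of the constant functor. It acts on the homology of $\CC_r(E^L)$ through the exact functor $\CC_r\circ E$. We claim that $u$ acts invertibly. Represent it by an exact sequence
\[
0\to\Z\to Q\to P\to\Z\to0,
\]
where $P$ is a direct sum of linearised representable functors. Let $x\in\mathcal C\cap X_l$. The cyclic group $\Aut(x)\subseteq\Z/(l+1)$ acts freely on the arrows out of~$x$. So $P(x)$ is a free $\Z[\Aut(x)]$-module. This group acts faithfully by rotations on the $\T$-orbit of $t\mapsto\floor{(l+1)t/L}$ in~$O_x$. So $u$ restricts to a generator of $H^2(\Aut(x);\Z)$, which is invertible in Tate cohomology. Hence $Q(x)$ is cohomologically trivial. It is also $\Z$-free, and therefore projective over $\Z[\Aut(x)]$ (see \cite[Section~VI.8]{Bro}). By Lemma~\ref{lem:rows}.(1), $\CC_r(E(P))$ and $\CC_r(E(Q))$ are acyclic. So $u$ acts as the composite of two invertible connecting maps.

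Thus $q_1\dotsm q_n$ kills the homology of $\CC_r(E^L)$. Theorem~\ref{the:loops} and Lemma~\ref{lem:rows}.(2) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:localisation}}]
Let $z\in C_r(D)$ with $\partial z\in C_r^{\mathrm{fin}}(D)$. After scaling~$z$ and enlarging~$S$, we have~\eqref{eq:growth} with $c=0$ and rational~$\varepsilon$, and $\partial z$ is supported in some~$X^R$. Enlarge $R$ so that Proposition~\ref{pro:torsion} holds with $\theta=\varepsilon/(4\nu(p))$. We work modulo chains supported in~$X^R$. Then $z$ is a cycle, and we must show that it is a boundary.

Let $L_i=2^iL_0$, where $L_0$ is large and $\varepsilon L_0\in4\N$. Let $M_i:=\widehat{\CC}_{r+\varepsilon/2}(E^{L_i})$. Its homology is killed by $\pi^{\varepsilon L_i/4}$. Let $z_i\in M_i$ be the part of~$z$ with $\ell(x)\le L_i$. Since $\partial z_i=-\partial(z-z_i)$, \eqref{eq:growth} gives $\partial z_i\in\pi^{\varepsilon L_i}M_i$. So $\partial z_i=\partial y_i$ with $y_i\in\pi^{3\varepsilon L_i/4}M_i$. The cycles $c_i:=z_i-y_i$ converge to~$z$, and $c_{i+1}-c_i\in\pi^{3\varepsilon L_i/4}M_{i+1}$. Therefore,
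\[
c_{i+1}-c_i=\partial y_i'\quad\text{with}\quad y'_i\in\pi^{\varepsilon L_{i+1}/8}M_{i+1}.
\]
In addition, $c_0=\partial y$ with $y\in K\otimes M_0$. The chain $y_i'$ is supported in $\ell(x)\le L_{i+1}$. So $y+\sum y_i'$ converges and satisfies~\eqref{eq:growth} with $\varepsilon/8$ instead of~$\varepsilon$. Its boundary is~$z$.
\end{proof}

\section{Analytic cyclic homology of crossed products}
\label{sec:crossed}

Let $g\in G$ have finite order and let $\langle g\rangle$ act on a dagger algebra~$B$. The \emph{twisted complex} $C_r(B,g)$ is the space of $\langle g\rangle$-coinvariants of the sequences in Definition~\ref{def:Cr}, where $t$ and the last face map apply $g^{-1}$ to the tensor factor that they move to the front. So $C_r(B,1)=C_r(B)$. The centraliser $Z_g$ acts on $C_r(A^\ddagger,g)$. Derived tensor products are totalised with direct sums.

\begin{theorem}\label{the:main}
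Let any group~$G$ act on a unital dagger algebra~$A$ by bounded automorphisms. For $m\ge p$, there are zigzags of quasi-isomorphisms
\[
\HAC\bigl((A\rtimes G)^\dagger\bigr)_m\simeq\bigoplus_{(g)\ p\text{-regular}}K\otimes^{\mathbb L}_{K[Z_g]}C_{r_m}(A^\ddagger,g),
\]
compatible with change of~$m$. The summand for $g=1$ is $K\otimes^{\mathbb L}_{K[G]}\HAC(A^\ddagger)_m$.
\end{theorem}

It remains to compute $C_r^{\mathrm{fin}}(D)$. Let $\mathcal P$ be the set of pairs $\alpha=(g,\sigma)$, where $\sigma\subseteq G$ is finite and nonempty and $g\sigma=\sigma$. This forces $g$ to have finite order. Order $\mathcal P$ by inclusion of~$\sigma$ for equal~$g$. The group~$G$ acts on~$\mathcal P$ with finite stabilisers. Let $Y_\alpha$ be the cyclic set of sequences in~$\sigma$ with $x_{i+n+1}=gx_i$, modulo~$\langle g\rangle$. It maps to~$X$. Let $C_\alpha$ be the complex of families indexed by~$Y_\alpha$ that satisfy~\eqref{eq:growth}.

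Write the tensors over a sequence~$x$ as $\bigotimes_i\delta_{x_{i-1}}^{-1}a_i\delta_{x_i}$ with $a_i\in A^\ddagger$. Mapping this to $a_0\otimes\dots\otimes a_n$ defines a chain map $C_\alpha\to C_r(A^\ddagger,g)$. These maps are compatible with the order on~$\mathcal P$ and with the action of~$G$.

\begin{lemma}\label{lem:finite}
If $g$ is $p$-regular, then $C_\alpha\to C_r(A^\ddagger,g)$ is a quasi-isomorphism. Otherwise, $C_\alpha$ is acyclic.
\end{lemma}

\begin{proof}
If a cyclic permutation of order~$p$ fixes an element of~$Y_\alpha$, then $g=h^p$ for some $h\in\langle g\rangle$. This is impossible if $p$ divides the order of~$g$. Then all stabilisers have order prime to~$p$. So Lemma~\ref{lem:rows} applies with $c=0$ to the cyclic module that any lattice defines on~$Y_\alpha$. Since $\ell(x)=O(n+1)$ on~$Y_\alpha$, the complex $C_\alpha$ is the union of the resulting acyclic complexes $K\otimes\widehat{\CC}_{r+\varepsilon}$.

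Let $g$ be $p$-regular. Let $U=V[\sigma]$ be the permutation module of~$\langle g\rangle$. For any~$B$, there is a chain map $\Tr\colon C_r(B\otimes\End U,g)\to C_r(B,g)$ given by
\[
\bigotimes\nolimits_i(b_i\otimes m_i)\mapsto\operatorname{tr}(g\,m_0\dotsm m_n)\bigotimes\nolimits_ib_i.
\]
We claim that it is a quasi-isomorphism. The order of~$g$ is invertible in~$V$, so $U\cong V\oplus U'$ equivariantly. Let $P$ be the projection onto~$V$ and $\iota(b)=b\otimes P$. Then $\Tr\circ\iota=\mathrm{id}$. Consider the homomorphisms $m\mapsto m\otimes P$ and $m\mapsto P\otimes m$ from $\End U$ to $\End U\otimes\End U$. After tensoring with~$B$ and applying $\Tr$ to the first factor, they induce $\iota\circ\Tr$ and the identity, respectively. They are conjugate by the rotation of $(U'\otimes V)\oplus(V\otimes U')$. This is joined to the identity by an element of $\mathrm{SL}_2(\Z[t])$. So there is an equivariant polynomial homotopy between them.

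Such homotopies induce chain homotopies. Indeed, the Cartan formula \cite[Section~4.1]{Lod} writes the action of $d/dt$ as a commutator with~$\partial$. The operators in it have integer coefficients and change the degree by one. They descend from the complex of the crossed product by~$\langle g\rangle$ to the twisted complex because $d/dt$ kills $V[\langle g\rangle]$. In degree~$n$, we integrate polynomials of degree $O(n)$ over $[0,1]$. This only creates denominators of valuation $O(\log n)$. The claim follows.

Let $e_{x,y}$ be the matrix units in $\End U$. Sending the tensor over~$x$ above to $\bigotimes_i(a_i\otimes e_{x_{i-1},x_i})$ embeds $C_\alpha$ into $C_r(A^\ddagger\otimes\End U,g)$. The remaining tuples of matrix units span a complementary subcomplex, on which $\Tr$ vanishes. So $\Tr$ restricts to a quasi-isomorphism on~$C_\alpha$. This restriction is the map in the statement.
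\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:main}}]
Let $\mathcal D$ be the total complex of
\[
\Bigl(\bigoplus_{\alpha_0<\dots<\alpha_q}C_{\alpha_0}\Bigr)_G,\qquad q\ge0,
\]
with the simplicial boundary in the direction of~$q$. The maps $Y_\alpha\to X$ give a chain map $\mathcal D\to C_r^{\mathrm{fin}}(D)$. Filter both sides by the size of the range of the sequence~$x$. These filtrations are increasing and exhaustive. Let $C^\alpha$ be the quotient of~$C_\alpha$ on the sequences with range exactly~$\sigma$. Each $X^R$ involves only finitely many orbits in~$\mathcal P$, and stabilisers are finite. So the associated graded of $C_r^{\mathrm{fin}}(D)$ is $(\bigoplus_\alpha C^\alpha)_G$. That of~$\mathcal D$ is $(\bigoplus_\alpha C^\alpha\otimes K[\mathcal P_{\ge\alpha}])_G$, where $K[-]$ denotes the simplicial chain complex of a poset. The poset $\mathcal P_{\ge\alpha}$ has a least element, so it is equivariantly contractible. Hence $\mathcal D\to C_r^{\mathrm{fin}}(D)$ is a quasi-isomorphism.

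Let $\mathcal P_g\subseteq\mathcal P$ be the set of pairs with first entry~$g$. Filter $\mathcal D$ by~$q$. Lemma~\ref{lem:finite} and the exactness of coinvariants for finite groups give a quasi-isomorphism
\[
\mathcal D\to\bigoplus_{(g)\ p\text{-regular}}K[\mathcal P_g]\otimes_{K[Z_g]}C_r(A^\ddagger,g).
\]
The poset $\mathcal P_g$ is directed, and $Z_g$ acts on it with finite stabilisers. So $K[\mathcal P_g]$ is a projective resolution of~$K$ over $K[Z_g]$. All these maps commute with change of~$r$. Now combine them with Theorem~\ref{the:localisation} and Proposition~\ref{pro:model}.
\end{proof}

\begin{corollary}
Let $G$ have a finite classifying space. Let $A$ be fine mod~$\pi$ and $\bar A=A/\pi A$. There is a convergent spectral sequence
\[
E^2_{ij}=H_i(G;\HA_j(\bar A))\Longrightarrow\HA_{i+j}(\bar A\rtimes G).
\]
\end{corollary}

\begin{proof}
The group is torsion-free, and $K$ has a finite resolution by finitely generated free $K[G]$-modules. Tensoring with it commutes with homotopy limits. So Theorem~\ref{the:main} gives a spectral sequence from $H_*(G;\HA_*(A^\ddagger))$ to $\HA_*(D)$. Linear growth bornologies and completions do not change the reduction mod~$\pi$. So $A^\ddagger$ and~$D$ are fine mod~$\pi$, with reductions $\bar A$ and $\bar A\rtimes G$.
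\end{proof}

\begin{example}
Let $G$ be finite. Then $A^\ddagger=A$, and the derived tensor products are coinvariants. For a finite $p$-group, we get $\HA_*(A\rtimes G)\cong\HA_*(A)_G$, whether or not the action has fixed points. So an orbifold has no twisted sectors for elements of order divisible by~$p$.
\end{example}

\section{Analytic cyclic homology of group algebras}

The following theorem is the formula from the introduction.

\begin{theorem}\label{the:group}
For every group~$G$ and $i\in\Z/2$,
\[
\HA_i(k[G])\cong\HA_i(V[G]^\dagger)\cong\bigoplus_{(g)\ p\text{-regular}}\ \bigoplus_{n\equiv i\bmod2}H_n(Z_g;K).
\]
\end{theorem}

\begin{proof}
The first isomorphism holds because $V[G]^\dagger$ is fine mod~$\pi$. For $A=V$, we have $C_r(A^\ddagger,g)=C_r(V)$ with the trivial action of~$Z_g$. Let $\alpha_n$ and $\alpha_n'$ be the basis vectors for $z_n$ and~$z_n'$. Then
\[
\partial\alpha_{2n}=\alpha_{2n-1}+(2n+1)\alpha'_{2n},\qquad\partial\alpha'_{2n+1}=2\alpha_{2n+1}-\alpha'_{2n},
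\]
where $\alpha_{-1}=0$, and $\partial$ vanishes on the odd part. After cancelling $\alpha'_{2n+1}$ against its boundary, the complex becomes $(a_n)\mapsto(a_{n+1}+2(2n+1)a_n)$. Its kernel on all sequences is spanned by $a_n=(-1)^n(2n)!/n!$. A product of $l$ consecutive odd numbers below $2n$ has valuation at least $\nu(p)l/(p-1)-O(\log n)$. For $2r<\nu(p)/(p-1)$, this shows that the cycle belongs to $C_r(V)$. It also shows that solving the recursion with $a_0=0$ preserves the growth condition, so the map is onto.

Thus $z\mapsto z_0$ is a quasi-isomorphism $C_{r_m}(V)\to K$. By Theorem~\ref{the:main}, the homology of $\HAC(V[G]^\dagger)_m$ for $m\ge p$ is a constant projective system with the asserted value. So the homotopy limit has the same homology.
\end{proof}

By~\cite{MM3}, this also computes the local cyclic homology of the $\pi$-adic completion of $V[G]$, which is isomorphic to $\HA_*(k[G])$.

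\begin{example}
If $G$ is torsion-free, or if all its torsion is $p$-primary, then $\HA_*(k[G])$ is $H_*(G;K)$ made periodic. So the algebra $k[G]$ in characteristic~$p$ determines the even and odd homology of~$G$ in characteristic~$0$. No completion of the group homology appears, even if $G$ is not finitely presented.
\end{example}

\begin{corollary}\label{cor:traces}
Let $P$ be an idempotent matrix over $V[G]^\dagger$. Let $\tau_g(P)$ be the sum of the coefficients of its trace over the conjugacy class of~$g$. Then $\tau_g(P)=0$ outside finitely many $p$-regular classes. If $1$ is the only $p$-regular element, then $\tau_1(P)\in\N$. The first assertion also holds for idempotent matrices over the group algebra of~$G$ over any field of characteristic~$p$.
\end{corollary}

\begin{proof}
The homomorphism $1\mapsto P$ and the trace map send the cycle in $C_r(V)$ above to a cycle~$z$ in $C_r(V[G]^\dagger)$ with $z_0=\operatorname{tr}P$. The functionals $\tau_g$ on~$z_0$ vanish on boundaries. By the proof of Theorem~\ref{the:main}, $z$ is homologous to a cycle that involves only finitely many conjugacy classes, all $p$-regular. The sum of $\tau_g(P)$ over all classes is the rank of the image of~$P$ under the augmentation. This gives the second assertion.

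Any field~$k$ of characteristic~$p$ is the residue field of some~$V$. If $y$ lifts an idempotent matrix over $k[G]$ to $V[G]$, then $y+(2y-1)\sum_{n\ge1}\binom{2n-1}{n}(y-y^2)^n$ converges over $V[G]^\dagger$ to an idempotent lift. Now reduce mod~$\pi$.
\end{proof}

\end{document}
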